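\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{parskip}

\title{The Optimal Cheating Probability in Quantum Oblivious Transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\rA}{\mathcal{A}}
\newcommand{\rB}{\mathcal{B}}
\newcommand{\rM}{\mathcal{M}}
\newcommand{\nul}{\varnothing}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\maketitle

\begin{abstract}
We determine how secure one-out-of-two oblivious transfer of bits can be made using quantum communication alone. Let $P_A$ be the probability that a dishonest sender learns the receiver's choice, and $P_B$ the probability that a dishonest receiver learns both bits. Our main result is that every protocol that is correct for honest parties, with any number of rounds, satisfies $(P_A+\frac72)(P_B+\frac72)\ge 18$. So one of the parties can always cheat with probability at least $3\sqrt2-\frac72\approx 0.7426$. We give a two-message protocol that attains this value exactly. The optimum was previously known to lie between $2/3$ and $3/4$.
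\end{abstract}

\section{Introduction}

Oblivious transfer lets a sender hand over one of two secrets without learning which one was taken. It is complete for secure two-party computation \cite{kilian}. Quantum communication cannot make it perfectly secure \cite{lo}, but it can prevent either party from cheating with certainty. We find the exact limit of that protection.

As an illustration, suppose Alice runs a laboratory and holds the yes-or-no results $x_0,x_1$ of two tests. Bob has paid for one result, $x_b$, and does not want to say which. Alice could send both results, giving away her secret. Bob could name his test, giving away his. They would like a conversation in which neither side can do much better than guess, however it deviates. How small can the larger of the two cheating probabilities be?

Chailloux, Kerenidis and Sikora \cite{cks} showed that the answer is between $0.5586$ and $3/4$ and left the optimum open. The lower bound was later raised to $2/3$ \cite{cgs,amiri}. We know of no further improvement on either side for a single transfer. We show that the answer is $3\sqrt2-\frac72$.

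\paragraph{Model of Oblivious Transfer} We use the stand-alone model of \cite{cks}. The parties exchange finitely many quantum messages, with no setup and no computational limits. When both are honest, nobody aborts and Bob always obtains $x_b$. A dishonest party succeeds by guessing the other party's secret without causing an abort.

\paragraph{Optimal Transfer in Two Messages} Theorem~\ref{thm:main} shows that no protocol lies below the hyperbola $(P_A+\frac72)(P_B+\frac72)=18$. Theorem~\ref{thm:protocol} shows that every point of the hyperbola with $P_B\in[\frac58,\frac56]$ is attained by a protocol with one message in each direction. This arc contains the symmetric point, so longer conversations do not help.

\paragraph{Curious parties} We close by solving the same problem for parties who follow the protocol and only afterwards measure what they hold. There the optimum is $(55+4\sqrt2)/82\approx0.7397$. Active deviations are therefore strictly stronger than curiosity.

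\paragraph{Techniques} Our argument resembles the analysis of interactive signaling by Mao, Paes Leme and Wang \cite{mpw}. They compute payoffs backwards from the last message by alternately taking concave hulls \cite{am}. They then find an optimal two-round protocol by peeling a prior into nested distributions that leave the other party indifferent, extending an argument of Bergemann, Brooks and Morris \cite{bbm}.

Both steps have analogues here. A cheater who holds the purification of the honest party's state can split it in any way, so his payoffs are concave and can be computed backwards. The product of two supporting hyperplanes, one for each cheater, is monotone along the protocol. In the quantum setting this is Kitaev's argument \cite{kitaev,abdr}, and it reduces the lower bound to an inequality about the final state. If the operators describing that state commute, they peel into nested elementary pieces. Three pieces matter, and $\frac72$ is the shift that makes all three equally good. Our protocol mixes these three pieces so that a dishonest Bob is indifferent between the basis states of his first message.

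The main new step is the inequality for operators that do not commute, where no nested decomposition is available. We prove it from two bounds on the overlap $\Tr\sqrt A\sqrt B$, Lemmas~\ref{lem:one} and~\ref{lem:two}, whose nonlinear terms cancel.

\paragraph{Related Work} The $3/4$ protocol of \cite{cks} is one of our three pieces. Chailloux, Gutoski and Sikora \cite{cgs} prove $2P_A+P_B\ge2$. They show that this is tight for a different notion of cheating, in which the receiver must still learn one of the bits with certainty.

Amiri et al.\ \cite{amiri} also derive the bound $2/3$. They give a scheme with cheating probabilities $3/4$ and about $0.729$, and mix it with a trivial scheme to reach about $0.74$. Those figures are averages over a batch of transfers, some of which are sacrificed for testing. Theorem~\ref{thm:main} shows that the pair $(3/4,0.729)$ is not attainable for a single transfer. Their mixture reappears in Section~\ref{sec:curious}, where we prove that it is optimal against curious parties.

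The optimum is known for the other basic two-party tasks. It is $1/2$ in the limit for weak coin flipping \cite{mochon,acgkm}, $1/\sqrt2$ for strong coin flipping \cite{kitaev,ck09}, and about $0.739$ for bit commitment \cite{ck11}. The protocols approaching these values use weak coin flipping with small bias $\epsilon$, which takes $\exp(\Theta(1/\sqrt\epsilon))$ rounds \cite{miller,wcf26}. Our protocol uses no coin flipping.

Lemma~\ref{lem:layer} compares the overlap with an integral of the kind studied by Frenkel \cite{frenkel} and by Hirche and Tomamichel \cite{ht}. To our knowledge this comparison is due to Beigi, Hirche and Tomamichel \cite{bht}. We include a short proof based on the argument of Powers and St{\o}rmer \cite{ps}.

\section{Quantum Protocols with a Dishonest Party}

\subsection{Base task}

At the end of a protocol Alice outputs $x=(x_0,x_1)\in\{0,1\}^2$ or aborts, and Bob outputs $(b,y)\in\{0,1\}^2$ or aborts. If both are honest, nobody aborts, $x$ and $b$ are independent and uniform, and $y=x_b$. This covers protocols that take $x$ and $b$ as inputs, by letting the parties draw their inputs uniformly. The cheating probabilities are
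\begin{align*}
P_A&=\sup\ \Pr[\text{honest Bob does not abort and Alice guesses } b],\\
P_B&=\sup\ \Pr[\text{honest Alice does not abort and Bob guesses } x],
\end{align*}
where each supremum is over all quantum strategies of the dishonest party.

\subsection{Example: three elementary transfers}\label{sec:example}

If Alice announces both bits then $(P_A,P_B)=(\frac12,1)$. If Bob announces $b$ and Alice replies with $x_b$ then $(P_A,P_B)=(1,\frac12)$.

The third transfer is the \emph{qutrit protocol} of \cite{cks}. A qutrit has basis $\ket\nul,\ket0,\ket1$. Bob sends half of the state $(\ket{\nul\nul}+\ket{bb})/\sqrt2$. Alice multiplies $\ket j$ by $(-1)^{x_j}$ for $j=0,1$ and returns the qutrit. Bob reads $x_b$ from the relative sign.

A dishonest Bob ends up with a vector $\phi_x=e_\nul+(-1)^{x_0}e_0+(-1)^{x_1}e_1$. For positive weights with $\theta_\nul+\theta_0+\theta_1=1$, Cauchy--Schwarz gives $\phi_x\phi_x^*\preceq\sum_k e_ke_k^*/\theta_k$ for every $x$. Hence every measurement $\{M_x\}$ satisfies
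\begin{equation}\label{eq:guess}
\frac14\sum_x\phi_x^*M_x\phi_x\ \le\ \sum_{k\in\{\nul,0,1\}}\frac{\norm{e_k}^2}{4\theta_k}.
\end{equation}
Equal weights give $P_B\le\frac34$. Alice sees a qutrit that reveals $b$ half of the time, so $P_A=\frac34$.

\subsection{Communication Protocol}

We use the usual normal form, with all randomness and measurements purified. There are finite-dimensional registers $\rA$ (Alice's), $\rM$ (the message) and $\rB$ (Bob's), initially in a pure product state $\ket\alpha\ket0\ket\beta$. In rounds $j=1,\dots,n$ the parties take turns applying a unitary $U_j$ to their own register together with $\rM$. The first mover begins by swapping $\rM$ into private storage that is never used again. We may therefore let a cheater hold $\rM$ before every move of the honest party.

At the end Alice measures $\rA$ with orthogonal projectors $P_x$ and $P_\bot$, and Bob measures $\rB$ with orthogonal projectors $\Pi_{b,y}$ and $\Pi_\bot$. The symbol $\bot$ means abort. We write $\Pi_b=\Pi_{b,0}+\Pi_{b,1}$, and $\ket\psi$ for the honest final state.

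\subsection{Payoffs}

Let $\pi^j(\rho)$ be the payoff of a dishonest Bob if, after round $j$, the register $\rA$ is in state $\rho$ and he holds its purification. By Uhlmann's theorem he can realize any splitting of $\rho$, and any extension of $\rho$ to $\rA\rM$. So
\[
\pi^n(\rho)=\max\Big\{\sum_x\Tr(P_x\rho_x)\ :\ \rho_x\succeq0,\ \sum_x\rho_x=\rho\Big\},
\]
which is the concave hull of $\max_x\Tr(P_x\rho)$. If round $j$ is Bob's then $\pi^{j-1}=\pi^j$. If it is Alice's then
\[
\pi^{j-1}(\rho)=\max\big\{\pi^j(\Tr_\rM U_j\sigma U_j^*)\ :\ \sigma\succeq0,\ \Tr_\rM\sigma=\rho\big\}.
\]
By induction, each set $\mathcal H_j=\{(\rho,s):\rho\text{ a state},\ 0\le s\le\pi^j(\rho)\}$ is compact and convex. Moreover $\pi^0(\ket\alpha\bra\alpha)=P_B$. The payoffs of a dishonest Alice are defined symmetrically.

\begin{lemma}[after Kitaev \cite{kitaev,abdr}]\label{lem:kitaev}
For every $\eta>0$ there are operators $Z$ on $\rA$ and $Y$ on $\rB$, with $Z\succeq P_x$ for all $x$ and $Y\succeq\Pi_b$ for all $b$, such that for all $t\ge0$,
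\[
\bra\psi(Z+t)\otimes I\otimes(Y+t)\ket\psi\ \le\ (P_B+\eta+t)(P_A+\eta+t).
\]
\end{lemma}

\begin{proof}
Say that a Hermitian $Z$ \emph{bounds} $\pi^j$ if $\Tr(Z\rho)>\pi^j(\rho)$ for all states $\rho$. Separating the point $(\ket\alpha\bra\alpha,P_B+\eta)$ from $\mathcal H_0$ gives a bound $Z_0$ for $\pi^0$ with $\bra\alpha Z_0\ket\alpha\le P_B+\eta$.

Suppose $Z_{j-1}$ bounds $\pi^{j-1}$. If round $j$ is Bob's, put $Z_j=Z_{j-1}$. If it is Alice's, consider the closed convex set
\[
\big\{(\Tr_\rM U_j\sigma U_j^*,\,s)\ :\ \sigma\text{ a state on }\rA\rM,\ s\ge\Tr[(Z_{j-1}\otimes I)\sigma]\big\}.
\]
By the recursion for $\pi^{j-1}$, it is disjoint from $\mathcal H_j$. Both sets project onto the set of all states, so a strictly separating hyperplane is the graph of a function $\rho\mapsto\Tr(Z_j\rho)$. Then $Z_j$ bounds $\pi^j$, and
\[
U_j^*(Z_j\otimes I)U_j\preceq Z_{j-1}\otimes I.
\]
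Construct $Y_0,\dots,Y_n$ in the same way for a dishonest Alice. All these operators are positive, since payoffs are nonnegative.

Let $\ket{\psi_j}$ be the honest state after round $j$. In each round only one of $Z_j,Y_j$ changes, and the other acts on a register that the round does not touch. Hence $\bra{\psi_j}(Z_j+t)\otimes I\otimes(Y_j+t)\ket{\psi_j}$ is nonincreasing in $j$. At $j=0$ it is at most $(P_B+\eta+t)(P_A+\eta+t)$. Finally $Z_n\succeq P_x$ because $\pi^n(\rho)\ge\Tr(P_x\rho)$, and likewise $Y_n\succeq\Pi_b$. Take $Z=Z_n$ and $Y=Y_n$.
\end{proof}

\section{Optimal Oblivious Transfer}

\subsection{Numerical example}\label{sec:numerical}

We first show how indifference improves the qutrit protocol. Take $\theta=(\frac25,\frac3{10},\frac3{10})$ in \eqref{eq:guess}. Bob's payoff is then at most $\frac58$ per unit of weight on $\ket\nul$, and at most $\frac56$ per unit of weight on $\ket0$ or $\ket1$.

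Alice can equalize these rates by mixing in the other two transfers. On $\ket\nul$ she announces both bits with probability $\frac13$. On $\ket j$ she announces $x_j$ with probability $\frac14$. Otherwise she proceeds as in the qutrit protocol. Bob's rates become
\[
\tfrac13\cdot1+\tfrac23\cdot\tfrac58=\tfrac34
\qquad\text{and}\qquad
\tfrac14\cdot\tfrac12+\tfrac34\cdot\tfrac56=\tfrac34,
\]
so $P_B\le\frac34$ still holds.

Alice now damps $\ket\nul$ more than $\ket b$. An honest Bob needs the two amplitudes to be equal only after this damping, so he can put weight $\frac8{17}$ on $\ket b$ instead of $\frac12$. This lowers $P_A$ from $\frac34$ to $\frac{25}{34}$. Note that $(\frac{25}{34}+\frac72)(\frac34+\frac72)=18$. We now show that no protocol does better.

\subsection{A lower bound for any number of rounds}

\begin{theorem}[Main Theorem]\label{thm:main}
Every oblivious transfer protocol satisfies
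\[
\Big(P_A+\frac72\Big)\Big(P_B+\frac72\Big)\ge18.
\]
In particular, $\max\{P_A,P_B\}\ge3\sqrt2-\frac72$.
\end{theorem}

We use two measures of overlap between positive semidefinite operators:
\[
Q(A,B)=\Tr\sqrt A\sqrt B,\qquad m(A,B)=\Tr A-\Tr(A-B)_+.
\]
The second has the standard variational forms
\begin{equation}\label{eq:m}
m(A,B)=\min_{0\preceq T\preceq I}\Tr[TA+(I-T)B]=\max\{\Tr H: H=H^*,\ H\preceq A,\ H\preceq B\}.
\end{equation}
Both functions are symmetric, homogeneous, nonnegative, and invariant under conjugating both arguments by a unitary. Both are superadditive, for example $Q(A+A',B+B')\ge Q(A,B)+Q(A',B')$. For $Q$ this follows from Lieb's concavity theorem \cite{lieb}. In particular, both are monotone in each argument.

The proof compares the final state with its images under flipping one or both of two signs. The next two lemmas handle these cases and are proved in Appendix~\ref{app}. All operators in them are positive semidefinite.

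\begin{lemma}[One flip]\label{lem:one}
For all $F,G,G'$,
\[
Q(9F+7G,\ 9F+7G')\ \ge\ 9\Tr F+3m(F,G)+3m(F,G')+m(G,G').
\]
\end{lemma}

\begin{lemma}[Two flips]\label{lem:two}
If $\Omega\succeq F,G$ and $\Omega'\succeq F',G'$, then
\[
Q(7F+7G+2\Omega,\ 7F'+7G'+2\Omega')\ \ge\ 9m(F,G')+9m(F',G)-2m(G,G').
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $Z$ and $Y$ from Lemma~\ref{lem:kitaev}. Define operators on $\rA$ by
\[
F=\Tr_{\rM\rB}\big(\Pi_0\ket\psi\bra\psi\big),\qquad
G=\Tr_{\rM\rB}\big(\Pi_1\ket\psi\bra\psi\big),\qquad
\Omega=\Tr_{\rM\rB}\big(Y\ket\psi\bra\psi\big).
\]
Honest parties do not abort. So $F+G$ is Alice's reduced state, $\Tr(F+G)=1$, and all three operators vanish on the range of $P_\bot$. Also $\Omega\succeq F,G$. With $W=7F+7G+2\Omega$ we have
\[
\bra\psi(Z+\tfrac72)\otimes I\otimes(Y+\tfrac72)\ket\psi=\tfrac12\Tr\big[(Z+\tfrac72)W\big].
\]
Since $\eta$ is arbitrary, it suffices to show that $\Tr[(Z+\frac72)W]\ge36$.

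For $i=0,1$ let $S_i=\sum_x(-1)^{x_i}P_x+P_\bot$. These are commuting unitary involutions. By correctness, $S_0\Pi_{0,y}\ket\psi=(-1)^y\Pi_{0,y}\ket\psi$, so $F$ commutes with $S_0$. Likewise $G$ commutes with $S_1$. Put
\[
F'=S_1FS_1,\qquad G'=S_0GS_0,\qquad c=m(F,G).
\]
Conjugating by $S_0$ and by $S_1$ shows that $m(F,G')=m(F',G)=c$.

Split $W$ as $\sum_x\sqrt WP_x\sqrt W$, which corresponds to the pretty good measurement \cite{hw}. Since $Z\succeq P_x$,
\begin{equation}\label{eq:pgm}
\Tr(ZW)\ \ge\ \sum_x\Tr\big(P_x\sqrt WP_x\sqrt W\big)\ =\ \frac14\sum_{S\in\{I,S_0,S_1,S_0S_1\}}Q(W,SWS).
\end{equation}
The term $S=I$ equals $\Tr W$. We have $W\succeq9F+7G$ and $W\succeq9G+7F$, so Lemma~\ref{lem:one} gives
\begin{align*}
Q(W,S_0WS_0)&\ge9\Tr F+6c+m(G,G'),\\
Q(W,S_1WS_1)&\ge9\Tr G+6c+m(F,F').
\end{align*}
For $S=S_0S_1$ we have $SWS=7F'+7G'+2S\Omega S$ and $S\Omega S\succeq F',G'$. Apply Lemma~\ref{lem:two} once as stated and once with the letters $F$ and $G$ exchanged. The average of the two bounds is
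\[
Q(W,SWS)\ge18c-m(G,G')-m(F,F').
\]
The three lower bounds add up to $9+30c$.

Finally, $F+G-\Omega$ lies below both $F$ and $G$. By \eqref{eq:m} we get $c\ge1-\Tr\Omega$, that is, $\Tr W\ge9-2c$. Therefore
\[
\Tr\big[(Z+\tfrac72)W\big]\ \ge\ \frac{15}4\Tr W+\frac{9+30c}4\ \ge\ \frac{15(9-2c)+9+30c}4=36.\qedhere
\]
\end{proof}

\paragraph{Where the constants come from} This remark is not needed for the proof. Suppose that $F,F',G,G'$ commute and $\Omega=\max(F,G)$. Each common eigenvector carries four eigenvalues $(f,f';g,g')$. As in \cite{mpw}, we can repeatedly subtract the largest possible multiple of the indicator of the support, which leaves a nested family of $0/1$ vectors. Both lemmas are equalities on $(1,1;1,1)$, $(1,0;0,0)$, $(1,0;1,0)$ and their symmetric images. These are the final states of the three transfers in Section~\ref{sec:example}, in the same order. So the bound is indifferent between the three, and an optimal protocol can mix them.

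\subsection{Short protocol}

\begin{theorem}[Two Messages Suffice]\label{thm:protocol}
For every $p\in[\frac58,\frac56]$ there is a two-message protocol with
\[
P_B=p\qquad\text{and}\qquad P_A=\frac{18}{p+\frac72}-\frac72.
\]
For $p=3\sqrt2-\frac72$ it has $P_A=P_B=3\sqrt2-\frac72$.
\end{theorem}

The protocol uses the parameters
\[
u=\frac{8(1-p)}3,\qquad v=\frac{3(2p-1)}2,\qquad q=\frac{16(1-p)}{7+2p}.
\]
They lie in $(0,1]$ and satisfy
\begin{equation}\label{eq:indiff}
(1-u)+\tfrac58u=p,\qquad\tfrac12(1-v)+\tfrac56v=p,\qquad(1-q)u=qv.
\end{equation}
The first two equations make a dishonest Bob indifferent, and the third gives correctness. At the symmetric point, $u=12-8\sqrt2$, $v=9\sqrt2-12$ and $q=6\sqrt2-8$.

\begin{enumerate}
\item Bob prepares two qutrits in the state $\sqrt{1-q}\,\ket{\nul\nul}+\sqrt q\,\ket{bb}$ and sends the second one to Alice.
\item Alice measures it with the four Kraus operators
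\[
\begin{gathered}
L_\nul=\sqrt{1-u}\,\ket\nul\bra\nul,\qquad L_j=\sqrt{1-v}\,\ket j\bra j\quad(j=0,1),\\
L_*=\sqrt u\,\ket\nul\bra\nul+\sqrt v\sum_{j=0,1}(-1)^{x_j}\ket j\bra j.
\end{gathered}
\]
She sends the outcome to Bob. With outcome $\nul$ she also sends $x_0$ and $x_1$. With outcome $j$ she also sends $x_j$. With outcome $*$ she returns the qutrit.
\item If Bob was told $x_b$, he outputs it. Otherwise he outputs $y=1$ if a test finds his qutrits in the state $(\ket{\nul\nul}-\ket{bb})/\sqrt2$, and $y=0$ if not. Nobody aborts.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:protocol}]
\emph{Correctness.} With honest parties the outcome is $\nul$, $b$ or $*$. In the first two cases Bob is told $x_b$. In the third, \eqref{eq:indiff} shows that his state is proportional to $\ket{\nul\nul}+(-1)^{x_b}\ket{bb}$, so $y=x_b$.

\emph{Dishonest Alice.} She receives only the state $(1-q)\ket\nul\bra\nul+q\ket b\bra b$. Hence
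\[
P_A=\frac{1+q}2=\frac{18}{p+\frac72}-\frac72.
\]

\emph{Dishonest Bob.} We may assume that he prepares a pure state $\sum_k\ket{\xi_k}\ket k$ and keeps the first factor. Let $a_k=\norm{\xi_k}^2$, so that $a_\nul+a_0+a_1=1$. We bound his success probability outcome by outcome.
\begin{itemize}
\item Outcome $\nul$ contributes at most $(1-u)a_\nul$.
\item Outcome $j$ has probability $(1-v)a_j$ and leaves him with no information about $x_{1-j}$. It contributes at most $\frac12(1-v)a_j$.
\item Outcome $*$ leaves him with the unnormalized vector $\phi_x$ of Section~\ref{sec:example}, where $\norm{e_\nul}^2=ua_\nul$ and $\norm{e_j}^2=va_j$. By \eqref{eq:guess} with $\theta=(\frac25,\frac3{10},\frac3{10})$, it contributes at most $\frac58ua_\nul+\frac56v(a_0+a_1)$.
\end{itemize}
By \eqref{eq:indiff} the total is at most $p(a_\nul+a_0+a_1)=p$. Theorem~\ref{thm:main} gives the reverse inequality $P_B\ge p$.
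\end{proof}

Two questions remain. We do not determine the optimal $P_A$ for every $P_B$ outside $[\frac58,\frac56]$, and we do not treat protocols in which honest parties may fail.

\section{Curious Parties}\label{sec:curious}

Suppose both parties run the purified protocol honestly, and afterwards one of them measures to guess the other's secret. Let $C_A$ be Alice's optimal success probability using $\rA$, and $C_B$ Bob's using $\rM\rB$. In the notation of the proof of Theorem~\ref{thm:main}, we have $C_A=1-m(F,G)$ and $C_B=\pi^n(F+G)$.

\begin{theorem}
Every protocol satisfies $C_B\ge1-\frac{5-2\sqrt2}2\big(C_A-\frac12\big)$, and equality is attained for each $C_A\in[\frac12,\frac34]$. The least possible value of $\max\{C_A,C_B\}$ is $(55+4\sqrt2)/82$.
\end{theorem}

\begin{proof}
Let $R=F+G$, $R'=F'+G'$ and $M=(R+R')/2$. The operator $M$ commutes with $S_0$ and $S_1$. By operator concavity of the square root, $D=2\sqrt M-\sqrt R-\sqrt{R'}$ is positive semidefinite. The four conjugates of $\sqrt R$ sum to $4\sqrt M-D-S_0DS_0$. The splitting used in \eqref{eq:pgm}, together with $\Tr(DS_0DS_0)\ge0$, gives in Hilbert--Schmidt norm
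\begin{align*}
16\,C_B\ \ge\ \norm{4\sqrt M-D-S_0DS_0}^2\ &\ge\ 2\norm{4\sqrt M-D}^2-16\\
&=\ 16\,Q(R,M)+4\,Q(R,R')-4.
\end{align*}
Put $\tau=1-m(R,R')$. By superadditivity, $\tau\le1-2m(F,G)=2C_A-1$. We also have $m(R,2M)=1$ and $m(2R,M)\ge m(R,M)=1-\tau/2$. Lemma~\ref{lem:nodes} with $r=\sqrt2$ and with $r=1$ gives
\[
Q(R,M)\ge1-\frac{2-\sqrt2}2\,\tau,\qquad Q(R,R')\ge1-\tau.
\]
Hence $C_B\ge1-(5-2\sqrt2)\tau/4$, which proves the inequality.

In the qutrit protocol $C_A\le\frac34$. A curious Bob has $\norm{e_k}^2=(\frac12,\frac14,\frac14)$, so \eqref{eq:guess} with $\theta_k$ proportional to $\norm{e_k}$ gives $C_B\le(3+2\sqrt2)/8$. This point lies on the line. So does the point $(\frac12,1)$ of the protocol that announces both bits. Choosing between the two protocols with an announced coin gives the segment between them, which meets the diagonal at $(55+4\sqrt2)/82$.
\end{proof}

\appendix

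\section{Proofs of the overlap inequalities}\label{app}

Throughout, $A,B,F,G,K,\Gamma$ and their decorated versions are positive semidefinite. We use three consequences of \eqref{eq:m}:
\begin{itemize}
\item $m(A+K,B+K)=m(A,B)+\Tr K$;
\item $m(A+\Gamma,B)\le m(A,B)+\Tr\Gamma$;
\item $\gamma\mapsto m(A,\gamma B)$ is concave and nondecreasing on $[0,\infty)$, and vanishes at $0$.
\end{itemize}

\subsection{One flip}

\begin{lemma}\label{lem:layer}
$\displaystyle Q(A,B)\ge\frac12\int_0^\infty m(A,s^2B)\,\frac{ds}{s^2}$.
\end{lemma}

\begin{proof}
Let $a=\sqrt A$, $b=\sqrt B$, $z_s=(a-sb)_+$ and $\varphi(s)=\Tr z_s^2$. The function $\varphi$ is continuously differentiable, with $\varphi'(s)=-2\Tr(z_sb)\le0$ and $\varphi(0)=\Tr A$.

Let $\Pi$ project onto the support of $z_s$. The operator $A-s^2B$ is the symmetrized product of $a-sb$ and $a+sb$, so
\[
\Tr(A-s^2B)_+\ \ge\ \Tr\Pi(A-s^2B)\ =\ \Tr z_s(a+sb)\ =\ \varphi(s)-s\varphi'(s).
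\]
Therefore
\[
\frac{m(A,s^2B)}{s^2}\ \le\ \frac{\varphi(0)-\varphi(s)+s\varphi'(s)}{s^2}\ =\ \frac d{ds}\,\frac{\varphi(s)-\varphi(0)}s.
\]
The last quotient tends to $0$ as $s\to\infty$, and to $\varphi'(0)=-2Q(A,B)$ as $s\to0$. Integrating proves the claim.
\end{proof}

\begin{lemma}\label{lem:nodes}
For $r\ge1$,
\[
Q(A,B)\ \ge\ \frac{(r-1)\,m(A,B)+m(A,r^2B)+m(r^2A,B)}{r+1}.
\]
\end{lemma}

\begin{proof}
Let $\ell$ be the piecewise linear function that agrees with $\gamma\mapsto m(A,\gamma B)$ at $0,r^{-2},1,r^2$ and is constant after $r^2$. By concavity and monotonicity, $m(A,\gamma B)\ge\ell(\gamma)$. By Lemma~\ref{lem:layer} it suffices to show that
\[
\frac12\int_0^\infty\ell(s^2)\,\frac{ds}{s^2}=\frac{(r-1)\ell(1)+\ell(r^2)+r^2\ell(r^{-2})}{r+1}.
\]
The function $\ell$ is a linear combination of the functions $\min(\gamma,w)$ for $w\in\{r^{-2},1,r^2\}$. For each of these, both sides equal $\sqrt w$.
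\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Apply Lemma~\ref{lem:nodes} with $r=\frac43$, $A=9F+7G$ and $B=9F+7G'$. The three coefficients are $\frac17,\frac37,\frac37$. First, $m(A,B)=9\Tr F+7m(G,G')$. Next, $r^2B\succeq16F$, so
\[
m(A,r^2B)\ge m(9F+7G,\,16F)=9\Tr F+7m(F,G).
\]
Symmetrically, $m(r^2A,B)\ge9\Tr F+7m(F,G')$. Adding the three terms gives the claim.
\end{proof}

\subsection{Two flips}

We show that an overlap accounts for two approximate common lower bounds at once, and then construct such bounds. The operator $H$ in the next proof is the harmonic mean of Anderson and Duffin \cite{ad}.

\begin{lemma}\label{lem:harmonic}
Suppose that each of $K_1,K_2$ lies below both $A+\Gamma_1$ and $B+\Gamma_2$. Then
\[
Q(A,B)\ \ge\ \Tr K_1+\Tr K_2-m(K_1,K_2)-2\Tr\Gamma_1-2\Tr\Gamma_2.
\]
\end{lemma}

\begin{proof}
Define
\[
L(A,B)=m(A,B/4)+\frac12\int_{1/2}^2m(A,s^2B)\,\frac{ds}{s^2}+\frac14\,m(A,4B).
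\]
Concavity gives $m(A,s^2B)\ge4s^2m(A,B/4)$ for $s\le\frac12$. Monotonicity gives $m(A,s^2B)\ge m(A,4B)$ for $s\ge2$. So Lemma~\ref{lem:layer} yields $Q(A,B)\ge L(A,B)$.

Put $\tilde A=A+\Gamma_1$ and $\tilde B=B+\Gamma_2$. Adding $\Gamma_1$ to the first argument raises $L$ by at most $(1+\frac34+\frac14)\Tr\Gamma_1$. Adding $\Gamma_2$ to the second raises it by at most $(\frac14+\frac34+1)\Tr\Gamma_2$. Hence
\[
Q(A,B)\ge L(\tilde A,\tilde B)-2\Tr\Gamma_1-2\Tr\Gamma_2.
\]

Work on the range of $R=\tilde A+\tilde B$. Write $\tilde A=\sqrt RD\sqrt R$ and $\tilde B=\sqrt RD'\sqrt R$, where $D,D'\succeq0$ and $D+D'=I$. Let $H=2\sqrt R\,DD'\sqrt R$.

For each $\gamma$, the operator $\sqrt R\min(D,\gamma D')\sqrt R$ lies below $\tilde A$ and $\gamma\tilde B$. By \eqref{eq:m}, its trace is at most $m(\tilde A,\gamma\tilde B)$. For scalars $d,d'\ge0$ with $d+d'=1$, direct integration gives
\[
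L(d,d')=\min\{\sqrt{dd'},\,2d,\,2d'\}\ge2dd'.
\]
Applying this to the eigenvalues of $D$ gives $L(\tilde A,\tilde B)\ge\Tr H$.

Now write $K_i=\sqrt R\,k\sqrt R$, where $0\preceq k\preceq D$ and $k\preceq D'$. Then
\[
k=(D+D')k(D+D')\ \preceq\ 2DkD+2D'kD'\ \preceq\ 2DD'D+2D'DD'\ =\ 2DD',
\]
so $K_i\preceq H$ for $i=1,2$. Thus $K_1+K_2-H$ lies below both $K_1$ and $K_2$. By \eqref{eq:m}, $\Tr H\ge\Tr K_1+\Tr K_2-m(K_1,K_2)$.
\end{proof}

\begin{lemma}\label{lem:common}
For all $F,G$ there are $K,\Gamma\succeq0$ with $K\preceq G$ and $K\preceq F+\Gamma$ such that
\[
2(\Tr K-2\Tr\Gamma)+7Q(F,G)\ \ge\ 9m(F,G).
\]
\end{lemma}

\begin{proof}
\emph{Reduction to rank one.} Let $P=(F-G)_+$ and $N=(G-F)_+$. Since $F+N=G+P$, there is a unitary $U$ such that the block rows satisfy $[\sqrt G\ \ \sqrt P]=[\sqrt F\ \ \sqrt N]\,U$. By the CS decomposition \cite[Chapter VII]{bhatia},
\[
U=\begin{pmatrix}U_1&0\\0&U_2\end{pmatrix}
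\begin{pmatrix}\cos\Theta&-\sin\Theta\\\sin\Theta&\cos\Theta\end{pmatrix}
\begin{pmatrix}V_1^*&0\\0&V_2^*\end{pmatrix},
\]
with $U_i,V_i$ unitary and $\Theta$ real diagonal.

Let $f_j,n_j,g_j,p_j$ be the $j$-th columns of $\sqrt FU_1,\sqrt NU_2,\sqrt GV_1,\sqrt PV_2$. Then $F=\sum_jf_jf_j^*$, and similarly for $N$, $G$ and $P$. The pair $(g_j,p_j)$ is a rotation of $(f_j,n_j)$, so
\[
f_jf_j^*+n_jn_j^*=g_jg_j^*+p_jp_j^*.
\]
Put $c_j=m(f_jf_j^*,g_jg_j^*)$ and $Q_j=Q(f_jf_j^*,g_jg_j^*)$. The last identity shows that $c_j\ge\norm{f_j}^2-\norm{p_j}^2$. Together with superadditivity, this gives
\begin{equation}\label{eq:sums}
\sum_jc_j\ge m(F,G),\qquad\sum_jQ_j\le Q(F,G).
\end{equation}

\emph{The rank-one case.} Fix $j$ and drop the index. Let $a=\norm f^2$, $b=\norm g^2$ and $d=b-c=\Tr(gg^*-ff^*)_+$. We claim that
\begin{equation}\label{eq:rankone}
Q-c\ \ge\ (\sqrt2-1)\min(c,d).
\end{equation}
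This is trivial if $ab=0$. Otherwise, on a plane containing $f$ and $g$, the operator $ff^*-gg^*$ has eigenvalues $a-c$ and $-d$. Its determinant is $|f^*g|^2-ab$. Hence $|f^*g|^2=c(a+d)$, and
\[
Q=\frac{|f^*g|^2}{\sqrt{ab}}=\frac{c(a+d)}{\sqrt{ab}}.
\]
If $c\le d$, then $a+d\ge2\sqrt{ad}\ge\sqrt{2ab}$, so $Q\ge\sqrt2\,c$. If $c>d$, note that $a\ge c$ and that $(a+d)/\sqrt a$ is increasing in $a$ for $a\ge d$. So $Q\ge\sqrt{bc}$, and since $b\le2c$,
\[
Q-c\ \ge\ \frac{d\sqrt c}{\sqrt b+\sqrt c}\ \ge\ (\sqrt2-1)\,d.
\]
This proves \eqref{eq:rankone}.

\emph{The construction.} Let $J=\{j:c_j>d_j\}$, and set
\[
K=\sum_{j\in J}g_jg_j^*,\qquad\Gamma=\sum_{j\in J}(g_jg_j^*-f_jf_j^*)_+.
\]
Then $K\preceq G$ and $K\preceq F+\Gamma$. By \eqref{eq:rankone} and the inequality $\frac72(\sqrt2-1)>1$,
\[
\Tr K-2\Tr\Gamma=\sum_{j\in J}(c_j-d_j)=\sum_j\big(c_j-\min(c_j,d_j)\big)\ \ge\ \sum_j\Big(\frac92c_j-\frac72Q_j\Big).
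\]
Now apply \eqref{eq:sums}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Apply Lemma~\ref{lem:common} to the pair $(F,G')$ to obtain $K_1,\Gamma_1$, and to the pair $(F',G)$ to obtain $K_2,\Gamma_2$. Then
\[
K_1\preceq F+\Gamma_1\preceq\Omega+\Gamma_1,\qquad K_1\preceq G'\preceq\Omega',\qquad
K_2\preceq G\preceq\Omega,\qquad K_2\preceq F'+\Gamma_2\preceq\Omega'+\Gamma_2.
\]
So Lemma~\ref{lem:harmonic} applies to $\Omega$ and $\Omega'$. By monotonicity $m(K_1,K_2)\le m(G,G')$, and therefore
\[
Q(\Omega,\Omega')\ \ge\ (\Tr K_1-2\Tr\Gamma_1)+(\Tr K_2-2\Tr\Gamma_2)-m(G,G').
\]
By superadditivity, the left-hand side of Lemma~\ref{lem:two} is at least
\[
7Q(F,G')+7Q(G,F')+2Q(\Omega,\Omega').
\]
Substituting the bound on $Q(\Omega,\Omega')$ and using Lemma~\ref{lem:common} for each pair, this is at least $9m(F,G')+9m(F',G)-2m(G,G')$.
\end{proof}

\end{document}
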